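\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Map}{\sf Map}
\DeclareMathOperator{\Nat}{\sf Nat}
\DeclareMathOperator{\Fun}{\sf Fun}
\DeclareMathOperator{\Emb}{\sf Emb}
\DeclareMathOperator{\Cov}{\sf Cov}
\DeclareMathOperator{\Tot}{\sf Tot}
\DeclareMathOperator*{\colim}{\sf colim}
\newcommand{\Cat}{{\sf Cat}}
\newcommand{\Ch}{{\sf Ch}}
\newcommand{\Adj}{{\sf Adj}}
\newcommand{\Spaces}{{\sf Spaces}}
\newcommand{\adj}{{\sf adj}}
\newcommand{\fr}{{\sf fr}}
\newcommand{\sL}{{\sf L}}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
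\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Factorization homology determines manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed framed smooth manifold, of any dimension, is determined by its factorization homology with coefficients in $(\infty,n)$-categories with adjoints. More precisely, the natural transformations between two such homology functors are exactly the framed embeddings of finite covers. We also construct this homology theory, and show that it is fully faithful in its coefficients, proving a form of a conjecture of Ayala \& Francis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we prove that factorization homology with adjoints is a complete invariant of closed framed manifolds, and that it recovers spaces of framed embeddings. This homology theory was proposed by Ayala \& Francis in \cite{AF1}. They conjectured that it exists and remembers its coefficients, and they derived the cobordism hypothesis from this conjecture. A second expectation runs through \cite{AF1} and \cite{AFR}: a theory which integrates over stratifications, rather than over finite subsets, ought to see the whole geometry of the manifold. The following table compares the two kinds of theory. Its last entry is our main result.

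\medskip
\begin{center}
\begin{tabular}{|p{3.2cm}|p{3.7cm}|p{4.6cm}|}
\hline
{\bf Coefficients} & $\mathcal E_n$-algebras & $(\infty,n)$-categories with adjoints\\ \hline
{\bf Integration over} & finite subsets & disk-stratifications\\ \hline
{\bf Sees embeddings} & only through $T_\infty\Emb^{\fr}$ & exactly\\ \hline
\end{tabular}
\end{center}
\medskip

Factorization homology with coefficients in $\mathcal E_n$-algebras depends on a manifold only through the embeddings into it of finite unions of disks. It therefore sees no more than the limit $T_\infty\Emb$ of the tower of embedding calculus \cite{We}. This tower loses information: it need not converge to diffeomorphism groups in high dimensions \cite{KK}, and it does not detect exotic smooth structures on simply connected $4$-manifolds \cite{KnK}. Ayala, Francis \& Rozenblyum suggested in \cite{AFR} that higher categorical coefficients should reach past its range of convergence. We show that with these coefficients there is no range at all.

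Let $\cC$ be a pointed $(\infty,n)$-category with adjoints. A solidly framed stratified space $D$ whose strata are disks has a space $\cC(D)$ of labelings, in which each $k$-dimensional stratum carries a $k$-morphism of $\cC$. For a framed manifold $M$, with one-point compactification $M^+$, factorization homology is
\[
\int_M\cC~:=~\colim_{M^+\to D}\cC(D)~,
\]
the colimit over transverse pointed maps to such $D$. Precise definitions are in \S\ref{sec.prelim} and \S\ref{sec.fact}. We regard $\int_M$ as a functor from pointed $(\infty,n)$-categories with adjoints to spaces.

For framed $n$-manifolds $M$ and $N$, let $\Cov^{\fr}(M,N)$ be the moduli space of diagrams
\[
M\longleftarrow\widetilde M\hookrightarrow N
\]
consisting of a finite covering, possibly empty, and a framed open embedding. As usual, a framed embedding includes a homotopy between the two framings. Such a diagram induces a transformation $\int_M\to\int_N$.

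\begin{theorem}\label{main}
Let $n\geq1$, and let $M$ and $N$ be framed smooth $n$-manifolds, each the interior of a compact manifold with possibly empty boundary. The map
\[
\Cov^{\fr}(M,N)\xrightarrow{~\simeq~}\Nat\Bigl(\int_M,\int_N\Bigr)
\]
to the space of natural transformations is an equivalence.
\end{theorem}

\begin{cor}\label{cor.main}
For such $M$ and $N$, the space $\Emb^{\fr}(M,N)$ is a union of components of $\Nat(\int_M,\int_N)$. If $M$ and $N$ are closed, then the space of natural equivalences $\int_M\simeq\int_N$ is the space of framed diffeomorphisms $M\cong N$.
\end{cor}

There is no restriction on dimension or on handle dimension. For instance, the corollary applies to embeddings of a thickened surface $\Sigma\times\RR^2$ in a framed $4$-manifold, and it identifies the framed diffeomorphism group of any closed framed $4$-manifold as the automorphism group of a functor on $(\infty,4)$-categories.

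Theorem~\ref{main} says that the pairing $(M,\cC)\mapsto\int_M\cC$ is fully faithful in the manifold. It is also fully faithful in the coefficients. Let $\cM_n$ be the opposite of the $\infty$-category of pointed solidly $n$-framed stratified spaces and transverse maps (Definition~\ref{def.strat}).

\begin{theorem}\label{conj}
Factorization homology is a fully faithful functor
\[
\int\colon(\Cat_n^{\adj})^{\ast/}\hookrightarrow\Fun(\cM_n,\Spaces)~.
\]
Its value on the pasting diagram of $T\in\mathbf\Theta_n$ is naturally $\Map(T,\cC)$. Its value on $\RR^k$ is the space of $k$-endomorphisms of the base point of $\cC$.
\end{theorem}

This is Conjecture~1.2 of \cite{AF1}, with two qualifications. First, we model stratified spaces by transverse maps, rather than by conically smooth constructible bundles. Informally, a constructible bundle over an interval is the mapping cylinder of a transverse map, but we do not prove that the two models are equivalent. Second, that conjecture asks for agreement with the vari-framed theory of \cite{AFR} on all vari-framed spaces. We establish the expected values on $\mathbf\Theta_n$ and on Euclidean spaces, and make no claim about the remaining ones. By the erratum to \cite{AFR}, the vari-framed functor need not be fully faithful when $n\geq3$.

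\medskip

The proof of Theorem~\ref{main} has two parts. The first identifies the $(\infty,n)$-category of transverse maps from cubes to $D$ as the free $(\infty,n)$-category with adjoints on the cells of $D$ (Theorem~\ref{cells}). This is a form of the tangle hypothesis of Baez \& Dolan \cite{BD}, with singularities. Lurie formulated such statements in \cite{Lu1} and outlined proofs by Morse theory; see also \cite{GP}, and see \cite{AF3} for a proof for tangles of dimension one. We need the statement in full, so we include a proof. It proceeds by a van Kampen theorem and an induction on the first coordinate, and does not use Morse theory.

The second part cuts a manifold along parallel copies of finitely many hypersurfaces. As a source of transverse maps, the manifold is computed by a colimit over these refinements, because generic cuts are transverse. As a target, it is the \emph{limit} of the same refinements, because a defect cannot lie on each of two disjoint cuts and nowhere else. These two facts together give Theorem~\ref{main}.

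\medskip

Several ideas are borrowed. Transverse maps of cell complexes go back to \cite{BRS}, and sheaves on transverse maps were proposed as a model for categories with duals by Smyth \& Woolf \cite{SW}. Our use of cuts follows \cite{Lu1} and \cite{CS}. Theorem~\ref{vK} is patterned on the Seifert--van Kampen theorem of \cite[\S A.3]{Lu3}, and its proof uses a corrugation in the manner of Gromov. Lemma~\ref{squiggle} is a smooth version of the squiggle calculus of Riehl \& Verity \cite{RV}. Lemma~\ref{compress} is a form of the compression theorem \cite{RS}; an h-principle plays a similar role in \cite{AF3}. For $n=1$, the natural symmetries of Hochschild homology were studied in \cite{AMR}.

\subsection{Notation}
\begin{itemize}
\item $\Cat_n$ is the $\infty$-category of $(\infty,n)$-categories. Its full subcategory $\Cat_n^{\adj}$ consists of those in which every $k$-morphism, $0<k<n$, has both adjoints.
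\item $c_k$ is the $k$-cell, and $\partial c_k$ is its boundary.
\item $\RR^j\subset\RR^n$ is spanned by the first $j$ coordinate vectors, and $B^k\subset\RR^k$ is the closed unit ball.
\item Limits and colimits are taken in the $\infty$-categorical sense.
\end{itemize}

\section{Preliminaries}\label{sec.prelim}

\subsection{Higher categories}
A \emph{flagged} $(\infty,n)$-category is an $n$-fold Segal space, or equivalently \cite{Ha} a Segal presheaf on $\mathbf\Theta_n$. The complete ones form $\Cat_n$. We write $\sL$ for the reflection of $n$-fold simplicial spaces onto $\Cat_n$, and call a map a \emph{categorical equivalence} if $\sL$ inverts it.

A map of flagged $(\infty,n)$-categories is a \emph{trivial fibration} if, on spaces of $j$-morphisms with any prescribed boundary, it is surjective on components for $j<n$ and an equivalence for $j=n$. Completion is fully faithful and essentially surjective. By induction on $n$, trivial fibrations are therefore categorical equivalences, and $A\to\sL A$ is a trivial fibration for flagged $A$.

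Let $\Adj$ be the following $2$-category. Its objects are $-$ and $+$. The category of morphisms from $\epsilon$ to $\epsilon'$ consists of finite linear orders and monotone maps, which are required to have and preserve a least element if $\epsilon=+$, and a greatest element if $\epsilon'=+$. Composition is concatenation, with the two adjacent elements identified when composing at $+$. The singletons give two generating $1$-morphisms $-\to+$ and $+\to-$.

\begin{theorem}[{\cite{SS}, \cite[Theorem 4.4.18]{RV}}]\label{RV}
For an $(\infty,2)$-category $\cC$, restriction to one generator identifies $\Map(\Adj,\cC)$ with the space of left adjoints in $\cC$. Restriction to the other identifies it with the space of right adjoints.
\end{theorem}

In particular, $\Cat_n^{\adj}\subset\Cat_n$ is reflective. We call a map an \emph{$\adj$-equivalence}, or a square an \emph{$\adj$-pushout}, if it becomes an equivalence, or a pushout, after reflection to $\Cat_n^{\adj}$.

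We use one h-principle.

\begin{theorem}[{\cite[Theorem 4.4.1]{EM}}]\label{EM}
Let $V\subset\RR^j$ be a hypersurface, $W\subset V$ a compact submanifold of positive codimension, and $G_t$ a homotopy starting at the Gauss map of $V$. After moving $W$ by a $C^0$-small isotopy of $V$, there is an isotopy in $\RR^j$ of a neighborhood of $W$ in $V$ whose Gauss maps approximate $G_t$. The same holds with compact parameters, and relative to a closed set near which $G_t$ is constant.
\end{theorem}

\subsection{Transversality}

\begin{definition}
A \emph{relation} on a manifold $U$ is a set $R$ of linear subspaces of its tangent spaces which is closed under enlargement. Its members are called \emph{transverse}. A point is \emph{regular} if its zero subspace is transverse.
\begin{itemize}
\item $R$ is \emph{open} if, for each $j$, the $j$-tuples of vectors with transverse span form an open subset of $TU^{\oplus j}$.
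\item $R$ is \emph{thin} if it is open and satisfies Sard's theorem, in this sense. Let $f\colon P\times Q\to U$ be smooth, with the image of $df$ everywhere transverse, and let $K\subset P$ be compact. Then, for a dense set of $q\in Q$, the subspace $df(T_pP)$ is transverse for all $p\in K$.
\end{itemize}
\end{definition}

Transversality to a closed submanifold is a thin relation. Thin relations are closed under pullback and finite intersection.

\begin{definition}
A \emph{frame} at $u\in U$ is a linear map $\RR^n\to T_uU$ with transverse image. An \emph{$n$-chart} is a triple $(U,R,\varphi)$, where $\varphi$ is a smooth field of frames. A morphism $(U,R,\varphi)\to(U',R',\varphi')$ is a smooth map $f$ with $df(R)\subset R'$, together with a Moore path of fields of frames along $f$ from $df\circ\varphi$ to $\varphi'\circ f$.
\end{definition}

Moore paths are smooth, are constant near their ends, and have a smooth length function $U\to[0,\infty)$. They compose by concatenation. Open covers make the category $\Ch_n$ of $n$-charts a site. A \emph{solidly $n$-framed} manifold is a manifold $N$ with a surjection $\RR^n\to TN$, which is dual to the injection used in \cite{AF1}. We regard it as a chart in which only the full tangent spaces are transverse.

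A sheaf of sets on $\Ch_n$ is \emph{open}, respectively \emph{thin}, if restriction to a smaller relation is injective, and each section $s$ extends to a largest relation, which is open, respectively thin. Members of this largest relation are called transverse to $s$. A presheaf of spaces $X$ is \emph{thin} if it is left Kan extended from thin charts. Every morphism to a thin chart factors through the pulled back relation. So this says that $X(U,R,\varphi)$ is the filtered colimit of the $X(U,R',\varphi)$ over thin $R'\supset R$, and thin sheaves of sets are examples.

The \emph{shape} $|P|$ of a presheaf $P$ on manifolds is the realization of the simplicial space of its germs along the standard simplices. Shape preserves colimits and finite products, inverts stalkwise equivalences, and carries a manifold to its homotopy type.

For a manifold $S$, put $Y^S(U,R,\varphi):=Y(U\times S,R\times0,\varphi)$, where $R\times0$ is generated by the subspaces $V\times0$ with $V\in R$. We define
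\[
\Map(X,Y):=\bigl|S\mapsto{\sf Hom}(X,Y^S)\bigr|~.
\]
This makes open sheaves into an $\infty$-category. Likewise, for a compact subset $K$ of a chart, $Y[K]$ denotes the shape of the sheaf of families of germs of sections of $Y$ along $K$.

\subsection{The higher category of a sheaf}
Let $X$ be a presheaf on $\Ch_n$. We define a simplicial presheaf $X_\bullet$ on $\Ch_{n-1}$. A section of $X_p$ over $(U,R,\varphi)$ consists of smooth functions $a_0\leq\dots\leq a_p$ on $U$, called \emph{cuts}, and a germ of a section of $X$ along
\[
\{(x,u)\mid a_0(u)\leq x\leq a_p(u)\}~\subset~\RR\times U~.
\]
Here $\RR\times U$ has the frame $(\partial_x,\varphi)$. Its relation is generated by the subspaces $\RR\partial_x\oplus V$ for $V\in R$, and by the zero subspaces along the cuts. We call sections of $X_1$ \emph{paths}.

If $X$ is thin then so is $X_p$. Indeed, $X\mapsto X_p$ preserves colimits, so we may assume $X$ is a thin chart. Then $V$ is transverse to a path if $\RR\partial_x\oplus V$ is transverse along its whole interval. This is open since the interval is compact, and it inherits the Sard property from $X$.

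\begin{definition}
The $n$-fold simplicial space $\Pi X=\Pi_nX$ is given by
\[
\Pi_0X:=|X|\qquad\text{and}\qquad\Pi_nX:=\bigl([p]\mapsto\Pi_{n-1}X_p\bigr)~.
\]
\end{definition}

Thus a point of $\Pi X$ is a section defined near a curvilinear box in $\RR^n$, which is divided by cuts in each direction. The subspace $\RR^n$ is transverse everywhere, and $\RR^{i-1}$ is transverse along the cuts in direction $i$. The functor $\Pi$ preserves colimits of presheaves, and it respects the mapping spaces defined above.

\subsection{Deformations}\label{sec.def}
We use three standard devices.
\begin{enumerate}
\item[(a)] An inclusion of sheaves on manifolds is an equivalence on shapes if each family over a disk, with boundary in the subsheaf, can be deformed into the subsheaf with its boundary staying there.
\item[(b)] For sections $s$ with Euclidean target, we may normalize the path of frames to have length one. We may also let it start at any frame which is joined to $ds\circ\varphi$ by a straight segment of frames. Neither change affects the homotopy type of a space of sections. The path then becomes an independent variable subject to open conditions. In particular, $C^1$-small perturbations of a compact family of maps are deformations of sections.
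\item[(c)] Let $\psi_t$ be a homotopy of self-maps of the source, with $\psi_0$ the identity. Suppose $d\psi_t$ carries the required subspaces to subspaces transverse to $s$. For the homotopies we use, $d\psi_t\circ\varphi$ is joined to $\varphi$ by an evident path of frames. Prefixing this path makes $s\psi_t$ a deformation of $s$.
\end{enumerate}

\begin{lemma}\label{collar}
Let $Y$ be an open sheaf.
\begin{enumerate}
\item Let $K$ be a compact solidly framed manifold with corners, stratified by its faces and by finitely many cooriented hypersurfaces with normal crossings. Give it the relation generated by the tangent spaces of its strata. Then $Y[-]$ carries unions of closed strata to pullbacks. For a closed stratum $e$, the homotopy fibers of $Y[e]\to Y[\partial e]$ are the spaces of sections with a prescribed germ along $\partial e$.
\item $\Pi Y$ is a flagged $(\infty,n)$-category.
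\end{enumerate}
\end{lemma}

\begin{proof}
For a compact family of sections, the nearby parallel copies of a stratum are transverse, by openness. So near a stratum, the normal directions are not needed for transversality. We may therefore apply (c) to a homotopy which collapses thin collars, using a linear homotopy of frames. This shows that the spaces in question are unchanged if we require sections to be constant across collars. For such collared sections, a homotopy of the restriction to a closed union of strata can be inserted in its collar. Hence strict fibers of restriction maps are homotopy fibers. This proves (1), since sections glue.

For (2), separate coincident cuts by a small perturbation. Then move the cuts to standard positions by an isotopy with upper triangular derivative. The argument for (1), with $\RR^{i-1}$ as the transverse subspace along a cut in direction $i$, gives the Segal conditions. If there is only one cut in direction $i$, then $\RR^{i-1}$ is transverse on the entire box. By (c), the box can then be contracted in all later directions. This is the constancy condition.
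\end{proof}

\subsection{Stratified spaces}
Let $N$ be a compact solidly framed manifold with boundary, and let $\widehat N$ be obtained by adding an outer collar $\partial N\times[0,\infty)$. Projection along the collar gives $\partial N$ a solid framing. Given an open sheaf $X'$ and a section $\phi\in X'(\partial N)$, we define $X=X'\cup_\phi N$ as the pushout of sheaves
\[
X'\xleftarrow{~\phi\circ{\sf pr}~}\partial N\times(0,\infty)\hookrightarrow\widehat N~.
\]
This sheaf is open. At a point mapping to $N$, a subspace is transverse if it surjects onto $TN$. By Lemma~\ref{collar}, for each open sheaf $Y$,
\begin{equation}\label{attach}
\Map(X,Y)~\simeq~\Map(X',Y)\underset{Y[\partial N]}\times Y[N]~.
\end{equation}

\begin{definition}\label{def.strat}
A \emph{solidly $n$-framed stratified space} is an open sheaf which, up to equivalence, is obtained from $\emptyset$ by finitely many such attachments. It is \emph{disk-stratified} if each $N$ is a ball. A \emph{pointed} one is obtained in the same way from the one-point chart $\DD^0$. We write $\cM_n$ for the opposite of the $\infty$-category of pointed stratified spaces, and $\cD\subset\cM_n^{\sf op}$ for the full subcategory of disk-stratified ones.
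\end{definition}

If $M$ is the interior of a compact solidly framed manifold $\overline M$, we put $M^+:=\DD^0\cup\overline M$. By Lemma~\ref{collar}, $\Map^{\ast/}(M^+,Y)$ is the space of compactly supported sections of $Y$ over $M$.

Up to homotopy and reflection, each solid framing of $B^k$ is the projection $\RR^n\to\RR^k$. We always use this one, and take $\widehat{B^k}=\RR^k$. A section over $S^{k-1}$ is \emph{generic} if each coordinate sphere $S^{i-1}\subset S^{k-1}$ is transverse. Suppose a section over $\RR^k$ is, outside $B^k$, the radial extension of a generic one. For $r_1\gg\dots\gg r_k\gg1$, the subspace $\RR^{i-1}$ is transverse along the faces $x_i=\pm r_i$ of the box $\prod_i[-r_i,r_i]$. So restriction to this box gives a $k$-morphism, which we call $\alpha$. It is independent of the $r_i$ up to contractible choice.

\begin{lemma}\label{globe}
For $k\leq n$, there are disk-stratified spaces $\partial\DD^k\subset\DD^k=\partial\DD^k\cup B^k$, with generic attaching map, such that evaluation at $\alpha$ gives equivalences
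\[
\Map(\DD^k,Y)\simeq\Map(c_k,\Pi Y)\qquad\text{and}\qquad\Map(\partial\DD^k,Y)\simeq\Map(\partial c_k,\Pi Y)
\]
for all open sheaves $Y$.
\end{lemma}

\begin{proof}
Let $\partial\DD^k$ be the union of two copies of $\DD^{k-1}$ along $\partial\DD^{k-1}$. By Lemma~\ref{collar}, a generic section over $S^{k-1}$ is a pair of sections over hemispheres with a common generic equator. By induction, generic sections are corepresented by $\partial\DD^k$, and they correspond to maps from $\partial c_k$. Attach $B^k$ along the universal one. For a fixed generic section, the fillings of the ball and the fillings of the box are both equivalent to the sections over $\RR^k$ which agree with its radial extension outside a compact set.
\end{proof}

A relation on $\RR^k$ is \emph{conical} if it is thin, is pulled back from $S^{k-1}$ away from the origin, and has only the full tangent space transverse at the origin. It is \emph{generic} if, for $1\leq i\leq k$, the subspace $\RR^i$ is transverse along $\RR^i\smallsetminus0$. Call a compact subset of a chart \emph{tame} if the relation along it is generated by finitely many subbundles defined over closed subsets. All of our compact sources are tame.

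\begin{lemma}\label{thin}
Each disk-stratified $D$ has a map to a thin sheaf $D^0$ such that $D[K]\simeq D^0[K]$ for all tame $K$, and $\Pi D\simeq\Pi D^0$. If $D=D'\cup_\phi B^k$, then $D^0$ is the pushout of
\[
(D')^0\longleftarrow\RR^k\smallsetminus0\hookrightarrow\RR^k~,
\]
where $\RR^k$ has the conical relation determined by $\phi$. Every attaching map is homotopic to a generic one.
\end{lemma}

\begin{proof}
The displayed pushouts define $D^0$. A subspace is transverse to a section of $D^0$ if it is transverse to the preimage of the center of the relevant disk. So $D^0$ is thin, by Sard's theorem applied to these preimages in turn.

For a tuple $r$ of radii in $(0,1]$, let $D^r$ be obtained by gluing the $i$-th copy of $\RR^k$ along $\{|a|>r_i\}$ instead of $\{|a|>1\}$. By (\ref{attach}) and induction, the quotient map $D\to D^r$ is an equivalence. A compact family of sections of $D^0$ over a tame set is submersive, on the required subspaces, near the preimage of each center. So it comes from $D^r$ for small $r$, uniquely in the colimit. Hence $D^0[K]\simeq\colim_rD^r[K]\simeq D[K]$, and likewise for $\Pi$.

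Finally, since $(D')^0$ is thin, a generic small rotation makes $\phi$ generic as a section of $(D')^0$. Now apply the first statement to the sphere with its coordinate spheres.
\end{proof}

Consequently, every disk-stratified space is built by finitely many pushouts along the maps $\partial\DD^k\to\DD^k$.

\section{Locality}

\begin{theorem}\label{vK}
A map of thin presheaves $X\to X'$ which is an equivalence on stalks induces a categorical equivalence $\Pi X\to\Pi X'$.
\end{theorem}

Let $\cH_n$ be the $\infty$-topos of sheaves on thin $n$-charts. Equivalences in $\cH_n$ are detected on stalks, because this is so for sheaves on a manifold \cite[\S7.2]{Lu2}. The theorem thus says that $\sL\Pi$ defines a colimit-preserving functor $\cH_n\to\Cat_n$. Since $\Pi(X\times\RR)\simeq\Pi X$, it follows that
\begin{equation}\label{tensor}
\sL\Pi(X\times P)~\simeq~\sL\Pi X\times|P|
\end{equation}
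for each sheaf $P$ on manifolds. For $n=0$, the theorem is a property of shape. In this section we fix $n\geq1$ and assume it for $n-1$.

\subsection{Cutting paths}
We will need variants of $X_\bullet$. A \emph{path system} is a simplicial thin sheaf $Q$ on $\Ch_{n-1}$ of the following form. There is a sheaf on each $\RR\times U$, natural in the chart $U$, whose sections have open sets of regular points. A $p$-simplex of $Q$ consists of cuts $a_0\leq\dots\leq a_p$ and a germ of a section between $a_0$ and $a_p$ which is regular along the cuts. We put $\Pi Q:=([p]\mapsto\Pi_{n-1}Q_p)$.

A \emph{local condition} is a condition on the germ of a section along an interval $[a,b]\times\{u\}$. We require that it be independent of the relation on $U$, preserved by pullback, open in $(a,b,u)$, and inherited by subintervals. Given a local condition, a simplex is \emph{small} if its whole interval satisfies it over each $u$. A simplex is \emph{divisible} if each of these intervals can be cut, at regular points, into intervals satisfying it.

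\begin{lemma}\label{cut}
The inclusion $K\subset G$ of the small simplices in the divisible simplices induces a categorical equivalence $\Pi K\to\Pi G$.
\end{lemma}

\begin{proof}
The functor $\sL\Pi_{n-1}$ has a right adjoint $\Cat_{n-1}\to\cH_{n-1}$. An $(\infty,n)$-category is a Segal object in $\Cat_{n-1}$, and this right adjoint preserves Segal objects. So it suffices to show that $K\to G$ is inverted by the localization onto Segal objects of $\cH_{n-1}$. A stalk functor and its right adjoint both preserve Segal objects, so this localization commutes with stalks. We may therefore work with the stalks $K_u\subset G_u$ at a point $u$ of a chart.

For a $1$-simplex $\gamma$ of $G_u$, let $P_\gamma$ be the poset of germs of regular cuts between its ends. Order the $\gamma$ by inclusion. Each simplex of $G_u$ lies in a least $\gamma$, its long edge. Hence $G_u$ is the colimit of the nerves of the $P_\gamma$, and $K_u$ is the colimit of their subcomplexes of small chains. It suffices to treat a single $\gamma$.

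Let $P\subset P_\gamma$ be finite. Choose a finite set $C$ of constant cuts which divides $\gamma$ into small intervals. By openness, we can take them distinct from the values at $u$ of the elements of $P$. Then each element of $C$ is comparable to each element of $P\cup C$. If a pair $a\leq b$ in $P\cup C$ is not small, some $c\in C$ lies strictly between $a$ and $b$.

Starting from the small chains in $P\cup C$, add the chains with ends $a$ and $b$, taking the pairs in increasing order of inclusion. For a given pair, add the chains through $c$ in order of length. Each is attached along the inner horn at $c$. So the inclusion of small chains in the nerve of $P\cup C$ is inner anodyne. Now pass to the filtered colimit.
\end{proof}

\subsection{Proof of Theorem~\ref{vK}}
Since $\sL\Pi$ preserves colimits of presheaves, it suffices to treat the inclusion $X'\subset X$, where $X$ is a thin chart and $X'$ is the sieve generated by an open cover. Call an interval small if it maps into a member of the cover. The map $X'_p\to K_p$ is an equivalence on stalks. By induction and Lemma~\ref{cut}, it remains to show that $\Pi_{n-1}G_p\to\Pi_{n-1}X_p$ is a levelwise equivalence. That is, we must deform a compact family of sections $s$ so that all of its lines in the first direction become divisible.

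Let $Z\subset\RR^n\times S$ be the compact union of the boxes of the family. For $j<n$, let $Z_j\subset Z$ be the union of the cuts in direction $j+1$, and put $Z_n=Z$. Let $O_j\supset Z_j$ be the open set on which $\RR^j$ is transverse to $s$. Choose compact sets $C_0\subset\dots\subset C_n$ with $Z_j\subset{\sf int}\,C_j$ and $C_j\subset O_j$. For $2\leq i\leq n$, choose a function $\rho_i$, with values in $[0,1]$, which vanishes near $Z_0\cup\dots\cup Z_{i-1}$ and equals $1$ near the closure of the complement of $C_{i-1}$. For a curve $\gamma=(\gamma_2,\dots,\gamma_n)$ in the $\epsilon$-ball of $\RR^{n-1}$, set
\[
\psi_t(z)~=~z+t\sum_{i\geq2}\rho_i(z)\,\gamma_i(z_1)\,e_i~.
\]
This map preserves $z_1$ and is $C^1$-close to the identity on each level set of $z_1$. So $d\psi_t$ is invertible for small $\epsilon$, however large $\gamma'$ may be. Near $Z_j$ it preserves $\RR^j$. Thus $s\psi_t$ is a deformation of $s$, with the same cuts. For small $\epsilon$, a compact set of divisible lines stays divisible. We also take $\epsilon$ so small that $s$ carries each set of diameter $4\epsilon$ near $Z$ into a member of the cover.

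For $z\in Z$, let $j$ be least with $z\in C_j$. Then $\rho_i=1$ on the $\epsilon$-neighborhood of $z$ for all $i\leq j$, once $\epsilon$ is small. By thinness, regular points are dense in $z+\RR^j$ near $z$. By compactness of the $C_j$, there is a $\delta\in(0,\epsilon/2)$ with this property: for every $z\in Z$, some $w\in z+\RR^j$ within $\epsilon/2$ of $z$ has its whole $\delta$-ball regular.

Choose $\gamma$ so that it is $\delta/2$-dense in the $\epsilon$-ball on every interval of length $\delta/2$. Then there is an $x$ within $\delta/2$ of $w_1$ for which $\gamma(x)$ is within $\delta/2$ of $(w_2-z_2,\dots,w_j-z_j,0,\dots,0)$. The point $\psi_1(x,z_2,\dots,z_n)$ is within $\delta$ of $w$, so it is regular. Thus each point of each line is within $\epsilon$ of a point of that line which is regular for $s\psi_1$. Such a line is divisible. \qed

\subsection{Adding singular points}
Let $Q$ be a path system in which each section has a closed set of \emph{special} points, compatibly with pullback, none of them regular. Let $Q'\subset Q$ consist of the simplices without special points. Suppose given a local condition, called \emph{standard}, such that:
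\begin{itemize}
\item each special point is interior to a standard interval;
\item in a standard interval containing a special point, all other points are regular.
\end{itemize}
Let $E\subset Q_1$ be a thin subsheaf of standard paths. Assume it contains each germ of a standard path whose interval over the base point has a special point. Put $E':=E\cap Q'_1$.

\begin{lemma}\label{add}
After applying $\sL$, the map $\Pi Q'\to\Pi Q$ is a cobase change of
\[
(\Delta^1\times\Pi E')\underset{\partial\Delta^1\times\Pi E'}\amalg(\partial\Delta^1\times\Pi E)\longrightarrow\Delta^1\times\Pi E~.
\]
\end{lemma}

\begin{proof}
Call an interval small if it is standard or has no special point. Every path is divisible. By Lemma~\ref{cut}, we may replace $Q$ by its small simplices $K$.

For $1\leq i\leq p$, let $O_i\subset K_p$ consist of the standard simplices whose $i$-th edge lies in $E$ and whose other edges have only regular points. Put $O_i':=O_i\cap Q'_p$. A germ in $K_p$ with a special point lies in exactly one $O_i$. Any other germ lies in $Q'_p$. So the map
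\[
Q'_p\underset{\coprod O_i'}\amalg\coprod_iO_i\longrightarrow K_p
\]
is an equivalence on stalks. Shrinking the other edges retracts the pair $(O_i,O_i')$ onto its degenerate simplices, which form the pair $(E,E')$. By Theorem~\ref{vK} for $n-1$, this is the asserted pushout in simplicial degree $p$.
\end{proof}

Let $\cC\in\Cat_n^{\adj}$. By the lemma, extending a functor $\Pi Q'\to\cC$ over $\Pi Q$ is a lifting problem for $\Pi E'\to\Pi E$ against the source-target map of $\cC$. That is a map between $(\infty,n-1)$-categories with adjoints. Hence this extension problem is unchanged if $\Pi E'\to\Pi E$ is replaced by a map of which it is an $\adj$-pushout.

\section{The free category on a cone}

\begin{theorem}\label{cone}
Let $1\leq k\leq n$, and give $\RR^k$ a generic conical relation. The $k$-morphism $\alpha$ defines an $\adj$-pushout
\[
\begin{array}{ccc}
\partial c_k&\longrightarrow&\Pi(\RR^k\smallsetminus0)\\
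\downarrow&&\downarrow\\
c_k&\xrightarrow{~\alpha~}&\Pi(\RR^k)~.
\end{array}
\]
If $k<n$, then $\alpha$ has both adjoints in $\sL\Pi(\RR^k)$.
\end{theorem}

We argue by induction on $n$. For $n=1$, a section of $\RR$ is a function which is increasing at each zero, together with a convex choice of frames. So $\alpha\colon c_1\to\Pi_1\RR$ is a levelwise equivalence. From now on $n\geq2$, and the theorem is assumed for $n-1$.

\subsection{Folds}
We begin with $k=1$. The claim is that $\alpha\colon c_1\to\Pi_n\RR$ is an $\adj$-equivalence.

Let $\cW$ be the sheaf on manifolds whose sections are cuts $a_0\leq a_1$ with a germ of a function $F(x,u)$ between them. A \emph{critical zero} is a point at which $F=\partial_xF=0$. For $m\geq1$, a sheaf $P$ over $\cW$ determines a thin sheaf $P^{(m)}$ on $\Ch_m$. A section of $P^{(m)}$ consists of:
\begin{itemize}
\item a section of $P$ such that, at each critical zero, $dF$ is nonzero on each transverse subspace;
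\item a Moore path $\xi(x,u)$ in $\RR^m$, from $dF\circ\varphi$ to the first coordinate vector $e$, which avoids $0$ at critical zeros.
\end{itemize}
By Theorem~\ref{vK}, the functor $\Phi_m(P):=\sL\Pi_mP^{(m)}$ preserves colimits of sheaves over $\cW$. Extending constantly in the last $m-1$ directions gives a natural map $\Phi_1\to\Phi_m$. If $P$ has no critical zeros, then $\Phi_1(P)\simeq\Phi_m(P)\simeq|P|$ by (\ref{tensor}).

Let $A_p$ be the sheaf of functions with $p+1$ cuts, along which $F\neq0$. We obtain a path system $\bA_n:=A_\bullet^{(n-1)}$. Its sections are hypersurfaces, together with a deformation to $e$ of the direction in which they fold.

\begin{remark}\label{finite}
Vanishing to order $r$ in $x$ is a condition of codimension $r$ on jets. By Thom's transversality theorem and \S\ref{sec.def}(b), the spaces of sections in this subsection and the next are unchanged if we require all zeros to have finite multiplicity in $x$.
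\end{remark}

\begin{lemma}\label{squiggle}
$\Pi\bA_2\simeq\Adj$. The two generators are the functions with one simple zero.
\end{lemma}

\begin{proof}
The proof of Lemma~\ref{collar} shows that $\Pi\bA_2$ is a flagged $(\infty,2)$-category. Its space of objects is $\{-,+\}$. Its $1$-morphisms are functions with simple zeros. These form a space with contractible components, indexed by the signs at the ends and the linear order $\pi_0\{F>0\}$.

The path $\xi$ exists, and is then a contractible choice, exactly when $\partial_tF>0$ at critical zeros. So a $2$-morphism is a function $F(x,t)$ on a square with this property, which is nonzero on the vertical sides and has simple zeros on the horizontal sides. Consider the vector fields $\partial_t+w\partial_x$, with $w=0$ near the vertical sides, whose derivative of $F$ is positive on $\{F=0\}$. They form a nonempty convex set. By following their flows, we may assume that $\partial_tF>0$ on the whole zero set.

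Now the positive sets $\Omega_0$ and $\Omega_1$ of the bottom and top sides satisfy $\overline\Omega_0\subset\Omega_1$, and the zero set is a graph over $\overline\Omega_1\smallsetminus\Omega_0$. Given $\Omega_0$ and $\Omega_1$, the graph is a convex choice. Given the graph, so is $F$. The pairs $(\Omega_0,\Omega_1)$ form a space with contractible components. These are indexed by the monotone maps $\pi_0\Omega_0\to\pi_0\Omega_1$ which preserve the components meeting the vertical sides. Vertical composition composes these maps, and horizontal composition concatenates them. This is $\Adj$.
\end{proof}

\begin{lemma}\label{folds}
The map $\sL\Pi\bA_2\to\sL\Pi\bA_n$ is an $\adj$-equivalence.
\end{lemma}

\begin{proof}
Put $m=n-1$. Call a map $P'\to P$ of sheaves over $\cW$ \emph{stable} if the square formed by $\Phi_1\to\Phi_m$ on it is an $\adj$-pushout. Stable maps are closed under composition and cobase change. If $f$ and $gf$ are stable, then so is $g$. Maps between sheaves without critical zeros are stable.

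By Remark~\ref{finite}, we can filter $A_\bullet$ by the subsheaves $A^k_\bullet$ in which zeros have multiplicity at most $k+1$. The lemma holds for $A^0_\bullet$, which has no critical zeros. For $k\geq1$, we apply Lemma~\ref{add} to $A^k_\bullet$, both for $\Phi_1$ and for $\Phi_m$. The special points are the zeros of multiplicity $k+1$. An interval is standard if $\partial_x^{k+1}F$ does not vanish on it. The hypotheses hold by Rolle's theorem. It suffices to show that $E'\to E$ is stable, for a suitable $E$.

\smallskip
\emph{The local model.}
Let $G$ be the sheaf of functions $g$ on intervals $[a_0,a_1]$ with the following properties:
\begin{itemize}
\item $g^{(k+1)}$ does not vanish, and $g^{(k)}$ vanishes at an interior point $x_\ast$;
\item $g(x_\ast)=0$, and $\mu:=\min(|g(a_0)|,|g(a_1)|)$ is positive;
\item all critical values of $g$ lie in $(-\mu/2,\mu/2)$.
\end{itemize}
Put $b:=(g'(x_\ast),\dots,g^{(k-1)}(x_\ast))\in\RR^{k-1}$, and let $G'\subset G$ be given by $b\neq0$. Regard $\RR\times G$ as a sheaf over $\cW$ by $F=c+g$. Then $E:=\{|c|<\mu\}$ is as in Lemma~\ref{add}, and $E'=E\smallsetminus Z$, where $Z=\{c=0,\,b=0\}$.

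The sheaf $\RR\times G$ is the union of $E$ and the open subsheaf $\{|c|>\mu/2\}$. The latter has no critical zeros, and it has the same shape as its intersection with $E$. So $E'\to E$ may be replaced by $(\RR\times G)\smallsetminus Z\to\RR\times G$. In turn, $(\RR\times G)\smallsetminus Z$ is the union of $\RR\times G'$ and an open subsheaf without critical zeros. So it suffices to show that
\begin{equation}\label{stable}
\RR\times G'\longrightarrow\RR\times G
\end{equation}
is stable.

\smallskip
\emph{Flattening.}
Regard $\widetilde G:=\RR\times G\times[0,\infty)$ as a sheaf over $\cW$ by $F=c+\sigma g$. Let $\widetilde G'\subset\widetilde G$ be given by $b\neq0$. Let $K\subset\widetilde G$ be the union of the subsheaves $\widetilde G'$ and $\{\sigma=0\}$. We claim that $\Phi_1$ and $\Phi_m$ invert:
\begin{enumerate}
\item[(i)] the inclusions of $\{\sigma=1\}$ in $\widetilde G$ and in $\widetilde G'$;
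\item[(ii)] the inclusion $K\subset\widetilde G$.
\end{enumerate}
Granting this, (\ref{stable}) is equivalent to $\widetilde G'\to K$. This is a cobase change of
\[
\RR\times G'\times\{0\}\longrightarrow\RR\times G\times\{0\}~.
\]
When $\sigma=0$, the function $F=c$ is independent of $x$, and we can contract $\xi$ to be independent of $x$ too. By (\ref{tensor}), the value of $\Phi_m$ on $\RR\times G\times\{0\}$ is $\sL\Pi_m\RR\times|G|$, and likewise for $G'$ and for $\Phi_1$. By induction, $\Pi_1\RR\to\Pi_m\RR$ is an $\adj$-equivalence. So the last map is stable, as required.

For (i), a compact family of sections can be deformed by adding a small constant to $\sigma$. Once $\sigma>0$, we divide $F$ by $\sigma^t$ for $t\in[0,1]$. This preserves the zeros, and rescales $dF$ along them.

For (ii), take a compact family of sections, with $\xi$ as in \S\ref{sec.def}(b). Let $\chi_\epsilon(b)=\chi(b/\epsilon)$, for a bump function $\chi$ which equals $1$ near $0$. If $k=1$, then $\chi_\epsilon=1$. First replace $\xi(x,u)$ by
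\[
\xi\bigl(x+t\chi_{\epsilon'}(b)(x_\ast-x),u\bigr)~.
\]
As $\epsilon'\to0$, critical zeros in the support of $\chi_{\epsilon'}$ accumulate only at points with $b=c=0$, and with either $x=x_\ast$ or $\sigma=0$. Where $\sigma=0$ we have $d\sigma=0$, since $\sigma\geq0$. There, every $x$ is a critical zero, and $dF=dc$. In both cases the conditions on the new path hold at the limit point. So this is a deformation for small $\epsilon'$. Afterwards, $\xi$ is independent of $x$ near $\{b=0\}$.

Next replace $\sigma$ by $\sigma_t=\sigma(1-t\chi_\epsilon(b))$, with $\epsilon\ll\epsilon'$. Consider a critical zero $(x,u)$ of $F_t=c+\sigma_tg$ in the support of $\chi_\epsilon$. If $\sigma_t=0$ there, then $c=0$ and $dF_t=dc$. Otherwise $g'(x)=0$. Since $g^{(k+1)}$ is bounded away from $0$, Taylor's formula gives
\[
|x-x_\ast|^k=O(|b|)\qquad\text{and}\qquad g(x)=O(|b|\,|x-x_\ast|)=o(\epsilon)~.
\]
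We have $d\sigma_t=O(1/\epsilon)$. Also, the derivative of $g$ in the $u$-directions vanishes at $x_\ast$ when $b=0$. Hence $c\to0$ and $dF_t-dc\to0$ as $\epsilon\to0$, uniformly over these critical zeros. At any point with $b=c=0$, the original family has a critical zero at $x_\ast$, with $dF=dc$. So all the required conditions hold for small $\epsilon$, by openness. At $t=1$, the function $\sigma_t$ vanishes near $\{b=0\}$, so the family lies in $K$. Both deformations preserve $K$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{cone} in codimension one}
We now account for the framing. Let $\cP$ be the contractible space of smooth paths $\omega\colon[0,1]\to\RR^n\smallsetminus0$ ending at $e_1$. Such a path is determined by its starting point $(p,v)\in\RR\times\RR^{n-1}$ and its difference $\delta$ from a straight path. Thus $\cP$ is an open subset of a Fr\'echet space, with coordinates $(p,v,\delta)$.

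For an open $O\subset\cP$, define a path system $H(O)$. Its sections are triples $(F,\omega,\xi)$ as follows.
\begin{itemize}
\item $F$ has zeros of finite multiplicity. At critical zeros, $dF$ is nonzero on transverse subspaces.
\item $\omega(x,u)$ is a path in $\RR^n$ from a point $(\partial_xF,v)$ to $e_1$. It lies in $O$ at the zeros of $F$.
\item $\xi(x,u)$ is a Moore path in $\RR^{n-1}$ from $dF\circ\varphi$ to $v$. It avoids $0$ at critical zeros.
\end{itemize}
Concatenating $(\partial_xF,\xi)$ with $\omega$, reparametrized to be constant near its ends, gives a map $\Pi H(\cP)\to\Pi_n\RR$. It is a levelwise equivalence, by Remark~\ref{finite} and reparametrization.

Call $O\subset\cP$ a \emph{box} if it is a product $I\times V\times V'$ of nonempty convex open sets in the three coordinates. Boxes cover $\cP$ and are closed under nonempty intersection. So their poset has the homotopy type of $\cP$, and is contractible.

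Call an interval small if the values of $\omega$ at its zeros lie in a single box. Zeros are isolated, so all paths are divisible. For a small interval, the poset of boxes containing these values is contractible: it is cofiltered if there is a zero, and it is the whole poset if not. So the sheaf of small simplices is, on stalks, the colimit of the $H(O)$. By Theorem~\ref{vK} and Lemma~\ref{cut},
\begin{equation}\label{boxes}
\colim_O\sL\Pi H(O)~\simeq~\sL\Pi_n\RR~.
\end{equation}

Fix a box, and points $v_0\in V$ and $\delta_0\in V'$. We can contract $(v,\delta)$ linearly to $(v_0,\delta_0)$, prolonging $\xi$ as we go. This replaces $H(O)$ by the path system of pairs $(F,\xi)$ in which $\xi$ ends at $v_0$, and $\partial_xF\in I$ at all zeros. There are two cases.
\begin{itemize}
\item If $0\notin I$, each path has at most one zero, and $\Pi H(O)\simeq c_1$.
\item If $0\in I$, then $v_0\neq0$. Scaling $F$ down removes the constraint involving $I$. Move $v_0$ to $\pm e$, and negate $F$ if necessary. This gives $\Pi H(O)\simeq\Pi\bA_n$.
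\end{itemize}
An inclusion of boxes therefore induces either an equivalence, or the inclusion $c_1\to\Pi\bA_n$ of a function with one simple zero. The latter is an $\adj$-equivalence, by Lemmas~\ref{squiggle} and~\ref{folds} and Theorem~\ref{RV}.

So, after reflection to $\Cat_n^{\adj}$, the diagram in (\ref{boxes}) is a diagram of equivalences over a contractible poset. Each of its terms is thus $\adj$-equivalent to $\sL\Pi_n\RR$. For a box with $0\notin I$ which contains the constant path, this map is $\alpha$.

Finally, for each sign, take a box containing the straight paths from $(p,\pm e)$ for $|p|\leq1$. These boxes give two functors $\Adj\to\sL\Pi_n\RR$. One carries the left adjoint to $\alpha$, and the other carries the right adjoint to $\alpha$. So $\alpha$ has both adjoints. \qed

\subsection{Proof of Theorem~\ref{cone} in higher codimension}
Let $k\geq2$. Write a section of $\RR^k$ as $s=(s_1,s')$, write frames as $k\times n$ matrices, and put $W=s^{-1}(0)$. A section is \emph{vertical} on an open set if, on that set:
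\begin{itemize}
\item $\partial_xs_1>0$, and $s'$ is independent of $x$;
\item each frame in its path has first column a positive multiple of $e_1$;
\item the length of the path, and the last $k-1$ rows of its frames, are independent of $x$.
\end{itemize}
Let $Q\subset(\RR^k)_\bullet$ be the path system of sections which are vertical near $W$.

\begin{lemma}\label{compress}
The map $\Pi Q\to\Pi(\RR^k)$ is a trivial fibration.
\end{lemma}

\begin{proof}
The moves in the proof of Lemma~\ref{collar} preserve verticality near $W$, so $\Pi Q$ is flagged. We are given a collared section on a $j$-cube, which lies in $Q$ near the boundary. We must deform it into $Q$, relative to the boundary. For $j=n$, we must do so with parameters. We use isotopies of the cube, and homotopies of the path of frames near $W$ through matrices of rank $k$. Both preserve transversality.

Let $\Omega\subset\RR^n$ be the half-space of vectors with positive first coordinate. Along $W$, the first rows of the frames form a path in $\RR^n\smallsetminus0$, from $ds_1\in\RR^j\smallsetminus0$ to $\Omega$. Near the boundary, this path stays in $\Omega$. It can be deformed to a path $G_t$ in $\RR^j\smallsetminus0$, constant near the boundary, followed by a path in $\Omega$. For $j=n$, this only uses the convexity of $\Omega$. For $j<n$, it holds because $(S^{n-1},S^{j-1})$ is $(j-1)$-connected and $\dim W+1\leq j-1$. Taking the first row is a fibration on matrices of rank $k$, so this deformation lifts to the frames.

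Now $W$ has positive codimension in the hypersurface $V=\{s_1=0\}$. Apply Theorem~\ref{EM} to $G_t$, and extend the result to an isotopy of the cube. For the transported section, the first row runs backward along a close approximation to $G_t$, then forward along $G_t$, and then within $\Omega$. Cancelling the first two parts, we may assume that along $W$ all first rows lie in $\Omega$.

Subtracting multiples of the first row from the others retracts such frames onto those with first column a positive multiple of $e_1$. On the initial frame $ds$, this is a change of the normal framing of $W$. By uniqueness of tubular neighborhoods, it is realized by an isotopy fixing $W$.

Near $W$, the hypersurface $V$ is now locally a graph over the last $j-1$ coordinates. Let $\pi$ be the projection onto $V$ in the first direction. The map $(s_1,s'\pi)$ has the same $1$-jet as $s$ along $W$. So it too is obtained from $s$, near $W$, by an isotopy. Finally, pull back the length and the last $k-1$ rows of the frames along $\pi$. The result is vertical near $W$. None of these steps changes the section where it was already in $Q$ near the boundary.
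\end{proof}

We apply Lemma~\ref{add} to $Q$. The special points are those of $W$, so $Q'=(\RR^k\smallsetminus0)_\bullet$. An interval is standard if the section is vertical near it. Since the relation is generic, the points $\pm e_1$ lie in open convex cones $C_\pm$ of regular points. Let $E$ consist of the vertical paths which start in $C_-$ and end in $C_+$. The hypotheses of Lemma~\ref{add} hold.

Declare $V\subset\RR^{k-1}$ to be transverse at $a'$ if $\RR e_1\oplus V$ is transverse along the line $\RR\times\{a'\}$. This is a generic conical relation on $\RR^{k-1}$. A path in $E$ determines a section of this chart, given by $s'$ and the last $k-1$ rows of the frames. Once lengths are normalized, the remaining data are a convex choice. Hence the pair $(\Pi E,\Pi E')$ is levelwise equivalent to
\[
\bigl(\Pi_{n-1}\RR^{k-1},~\Pi_{n-1}(\RR^{k-1}\smallsetminus0)\bigr)~.
\]
By induction, $\Pi E'\to\Pi E$ is an $\adj$-pushout of $\partial c_{k-1}\to c_{k-1}$. By Lemma~\ref{add}, $\Pi Q'\to\Pi Q$ is an $\adj$-pushout of its suspension $\partial c_k\to c_k$. The attached cell is the product of an interval with the box in $\RR^{k-1}$, which is $\alpha$.

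The ends of paths in $E$ lie in the contractible sets $C_\pm$. So $\Pi E$ maps to a single category of morphisms of $\sL\Pi(\RR^k)$. If $k<n$, then $\alpha$ has both adjoints, by induction. \qed

\section{Factorization homology with adjoints}\label{sec.fact}

\begin{theorem}\label{cells}
For each disk-stratified space $D$, the $(\infty,n)$-category $\sL\Pi D$ has adjoints. The maps $\partial c_k\to\Pi\partial\DD^k$ and $c_k\to\Pi\DD^k$ are $\adj$-equivalences. The functor $\sL\Pi$ carries pushouts along $\partial\DD^k\to\DD^k$ to pushouts in $\Cat_n^{\adj}$.
\end{theorem}

\begin{proof}
Let $D=D'\cup_\phi B^k$ with $\phi$ generic. By Lemma~\ref{thin} and Theorem~\ref{vK}, the map $\sL\Pi D'\to\sL\Pi D$ is a cobase change of $\sL\Pi(\RR^k\smallsetminus0)\to\sL\Pi(\RR^k)$. By Theorem~\ref{cone}, it is an $\adj$-pushout of $\partial c_k\to c_k$ along $\alpha$. For $k=0$ this is clear directly.

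Applied to the cells of $\DD^k$, this gives the second assertion. The third then follows. By Lemma~\ref{globe}, each $k$-morphism of $\Pi D$ is the image of $\alpha$ under a map $\DD^k\to D$. So it has both adjoints if $0<k<n$.
\end{proof}

Each $T\in\mathbf\Theta_n$ is built, as a flagged $(\infty,n)$-category, by finitely many pushouts along the maps $\partial c_k\to c_k$. By Lemma~\ref{globe}, the functor $Y\mapsto\Map(T,\Pi Y)$ is corepresented by a disk-stratified space $\langle T\rangle$. This is the \emph{pasting diagram} of $T$, and it is functorial in $T$. By Theorem~\ref{cells}, the map $T\to\Pi\langle T\rangle$ is an $\adj$-equivalence. We regard $\langle T\rangle$ as pointed by adding a disjoint point, and denote the result by $\langle T\rangle_+$.

\begin{definition}
Let $\cC$ be a pointed $(\infty,n)$-category with adjoints. For $D\in\cD$, put $\cC(D):=\Map^{\ast/}(\sL\Pi D,\cC)$. \emph{Factorization homology} is the left Kan extension of this functor from $\cD^{\sf op}$ to $\cM_n$:
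\[
\int_X\cC~:=~\colim_{X\to D}\cC(D)~.
\]
For a manifold $M$, we write $\int_M$ for $\int_{M^+}$.
\end{definition}

By Theorem~\ref{cells}, a point of $\cC(D)$ is a compatible labeling of the cells of $D$ by morphisms of $\cC$.

\begin{proof}[Proof of Theorem~\ref{conj}]
The values on $\langle T\rangle_+$ and on $(\RR^k)^+=\DD^k/\partial\DD^k$ are given by Theorem~\ref{cells}. Left Kan extension along a fully faithful functor is fully faithful. So it remains to treat the functor $\cC\mapsto\cC(-)$, with values in presheaves on $\cD$.

Its left adjoint is the colimit-preserving extension of $\sL\Pi$. For a presheaf $F$ on $\cD$, form the presheaf $T\mapsto F(\langle T\rangle_+)$ on $\mathbf\Theta_n$. Collapse the constant presheaf $F(\DD^0)$ to a point, and reflect to $\Cat_n^{\adj}$. This construction preserves colimits, and it carries the presheaf represented by $D$ to $\sL\Pi D$. Hence it is the left adjoint. For $F=\cC(-)$, the space $F(\DD^0)$ is contractible and $F(\langle T\rangle_+)\simeq\Map(T,\cC)$. So the counit is an equivalence.
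\end{proof}

\begin{remark}
For $D=(\RR^k)^+$, a section of $D^0$ is a submanifold of codimension $k$, with a normal framing and a homotopy from that framing to the constant one. So $\Pi D$ is the flagged category of framed tangles. In this case, Theorem~\ref{cells} is the tangle hypothesis, which \cite{AF1} derives from its conjecture.
\end{remark}

\section{Reconstruction}

In this section, $M$ and $N$ are framed $n$-manifolds, the interiors of compact manifolds $\overline M$ and $\overline N$.

\subsection{Refinements}

\begin{lemma}\label{arrangement}
There are smooth functions $f_1,\dots,f_d$ on $\overline M$, and commuting vector fields $\zeta_i$ on $\{|f_i|<2\}$ tangent to the boundary, with the following properties.
\begin{enumerate}
\item $\zeta_if_l=\delta_{il}$ wherever $|f_i|<2$ and $|f_l|<2$.
\item Each closed stratum of the stratification by the signs of the $f_i$ is a smooth ball after rounding corners.
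\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth triangulation of $\overline M$, with barycentric coordinates $t_v$. The functions $t_v/\max_wt_w$ are the coordinates of the standard subdivision of the simplices into cubes. Their level sets at $1/2$ are the midplanes of these cubes. They cross normally, and they divide $\overline M$ into the PL balls dual to the cubes.

At a point where several of these level sets meet, the corresponding functions can be varied independently within the simplex carrying the point. So mollifying them gives smooth hypersurfaces, which cross each other and the boundary normally, and whose closed strata have the same PL types. A smooth manifold which is a PL ball is diffeomorphic to a ball \cite{Mu}. Now choose compatible tubular neighborhoods of the hypersurfaces, and rescale.
\end{proof}

Extend these data over the outer collar by pullback. Let $\cJ_+$ be the poset of finite unions of open intervals with disjoint closures in $(-1,1)$. Let $\cJ\subset\cJ_+$ consist of the nonempty ones. As in \cite[Proposition 2.19]{AF2}, the functors $\pi_0\colon\cJ\to\mathbf\Delta$ and $\pi_0\colon\cJ_+\to\mathbf\Delta_+$ are the localizations at the inclusions which are bijective on components.

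For $J\in\cJ_+^d$, call a subspace $V\subset T_z\widehat{\overline M}$ transverse if
\[
V+{\sf span}\{\zeta_i\mid f_i(z)\in J_i\}
\]
is the whole tangent space. This relation is open, and it increases with $J$. Collapsing the open outer collar to the base point, as for $M^+$, gives a pointed open sheaf $M_J$. It is functorial in $J$, and $M_\emptyset=M^+$.

For a pointed open sheaf $Y$, let $Y(M;J)\subset\Map^{\ast/}(M^+,Y)$ be defined by the open condition that each intersection of level sets $\{f_i=c_i\}$, with $c_i\in\overline J_i$, is transverse.

\begin{lemma}\label{refine}
There is an equivalence $\Map^{\ast/}(M_J,Y)\simeq Y(M;J)$, natural in $J$ and $Y$. The functor $J\mapsto M_J$ inverts inclusions which are bijective on components. If $J\in\cJ^d$, then $M_J$ is disk-stratified.
\end{lemma}

\begin{proof}
Both spaces include, naturally in $J$, in the space defined by the same condition for $c_i\in J_i$. All three include in the space of sections which are transverse along the intersections of the levels through the midpoints of the intervals.

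Let $\psi$ be a self-map which moves points along the $\zeta_i$, collapses each closed interval of $J_i$ to its midpoint, and has positive derivative elsewhere. Precomposition with $\psi$ carries this last space into each of the other three. The linear homotopy from the identity to $\psi$ preserves all four. So they are all equivalent. The midpoints can be moved by flowing along the $\zeta_i$, which gives the second assertion.

If each $J_i$ is nonempty, the closed strata cut out by the midpoint levels are products of cubes with the balls of Lemma~\ref{arrangement}. By Lemma~\ref{collar}, a section is built by filling in these strata in order of dimension. For a section which is collared near the boundary of such a stratum, a smooth sphere just inside that boundary is transverse. Filling the stratum is then the same as filling this sphere by a ball. By (\ref{attach}) and induction, the sections over each closed union of strata are corepresented by a disk-stratified space.
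\end{proof}

\subsection{Manifolds as sources}

\begin{prop}\label{source}
For $D\in\cD$, the canonical map
\[
\colim_{J\in(\cJ^d)^{\sf op}}\Map^{\ast/}(M_J,D)\longrightarrow\Map^{\ast/}(M^+,D)
\]
is an equivalence. Consequently, for each presheaf $F$ on $\cD$,
\[
\colim_{M^+\to D}F(D)~\simeq~\colim_JF(M_J)~.
\]
\end{prop}

\begin{proof}
By Lemmas~\ref{thin} and~\ref{refine}, we may replace $D$ by $D^0$, and the terms of the colimit by the $D^0(M;J)$. These are the shapes of open subsheaves. So it suffices to show, for a single section $s$, that the poset of those $J$ with $s\in D^0(M;J)$ is contractible. It is nonempty, by thinness.

Consider a finite subposet. Choose finite sets $P_i\subset(-1,1)$ which meet every component of every $J_i$ that occurs. By thinness, there is a tuple $c=(c_i)$, with $c_i\notin P_i$, such that for each of our $J$, the section $s$ is transverse for the finite sets $(P_i\cap J_i)\cup\{c_i\}$. By openness, the same holds for small neighborhoods of these sets. Let $J'$ and $J_c$ be such neighborhoods of $P\cap J$ and of $c$. The natural inclusions
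\[
J\supset J'\subset J'\cup J_c\supset J_c
\]
give a nullhomotopy of the finite subposet.

For the last assertion, both sides preserve colimits in $F$, and they agree on representable presheaves.
\end{proof}

The next result computes factorization homology with free coefficients. It is the step which uses that $N$ has dimension exactly $n$.

\begin{prop}\label{free}
For $D\in\cD$, the canonical map
\[
\Map^{\ast/}(N^+,D)\longrightarrow\int_N\sL\Pi D
\]
is an equivalence.
\end{prop}

\begin{proof}
Let $F$ be the presheaf on $\cD$ represented by $D$, and let $F'=(\sL\Pi D)(-)$. Both carry cell attachments to pullbacks; for $F'$ this is Theorem~\ref{cells}. On the cells $\DD^k_+$, the map $F\to F'$ is the completion $\Pi D\to\sL\Pi D$, which is a trivial fibration. So if $K$ is obtained from $K'$ by attaching cells, the map
\begin{equation}\label{lift}
F(K)\longrightarrow F'(K)\underset{F'(K')}\times F(K')
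\end{equation}
is surjective on components. It is an equivalence if all the attached cells have dimension $n$.

By Proposition~\ref{source}, we must show that $\colim_JF(N_J)\to\colim_JF'(N_J)$ is an equivalence. Let $K^i_J\to N_J$ be the disk-stratified space which corepresents the germs of sections along the cuts in the first $i$ directions. It is functorial in $J$. Put
\[
G^i(J):=F'(N_J)\underset{F'(K^i_J)}\times F(K^i_J)~.
\]
Then $G^0(J)=F'(N_J)$. Every stratum of $N_J$ of dimension less than $n$ lies on a cut, so $G^d(J)\simeq F(N_J)$.

Fix all the $J_l$ with $l\neq i$, and regard $G^i$ and $G^{i-1}$ as simplicial spaces in the variable $J_i$. The $p+1$ cuts in direction $i$ are disjoint. So the additional data in $G^i_p$ consist of an independent lift over each of these cuts, relative to its intersection with $K^{i-1}_J$. That is,
\[
G^i_p~\simeq~G^{i-1}_p\underset{(G^{i-1}_0)^{p+1}}\times(G^i_0)^{p+1}~.
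\]
The map $G^i_0\to G^{i-1}_0$ is a base change of a map (\ref{lift}), so it is surjective on components. Hence $G^i_\bullet\to G^{i-1}_\bullet$ is a hypercover, and induces an equivalence of realizations. Now take the colimit over the other $J_l$, and induct on $i$.
\end{proof}

\subsection{Manifolds as targets}

\begin{prop}\label{target}
The canonical map
\[
\Map^{\ast/}(N^+,M^+)\longrightarrow\lim_{J\in\cJ^d}\Map^{\ast/}(N^+,M_J)
\]
is an equivalence.
\end{prop}

\begin{proof}
We treat one direction at a time. Fix $J_l\in\cJ_+$ for $l\neq i$, and write $F(J_i):=\Map^{\ast/}(N^+,M_J)$. By Lemma~\ref{refine}, $F$ is an augmented cosimplicial space $F^\bullet$. We must show that $F^{-1}\simeq\Tot F^\bullet$.

We claim that, if $J'$ lies to the left of a point $c$ and $J''$ to its right, with $c$ in neither closure, then the square
\begin{equation}\label{square}
\begin{array}{ccc}
F(\emptyset)&\longrightarrow&F(J'')\\
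\downarrow&&\downarrow\\
F(J')&\longrightarrow&F(J'\cup J'')
\end{array}
\end{equation}
is a pullback.

A point of any of these spaces is a compactly supported section $g$ over $N$. The vector fields $\zeta_l$ are tangent to $\partial\overline M$, and for $l\neq i$ they are tangent to the level $H=\{f_i=c\}$. So $g$ is transverse to $\partial\overline M$, to $H$, and to their intersection. Thus $N_0:=g^{-1}(\overline M)$ is a compact submanifold of $N$ of codimension zero. The hypersurface $\widetilde H:=g^{-1}(H)$ divides it into two parts $N'$ and $N''$, on which $f_ig\leq c$ and $f_ig\geq c$.

Send $g$ to the triple consisting of $N_0$, $\widetilde H$, and the germ of the section along $\widetilde H$. The space of such triples is the same for all four corners of (\ref{square}). Homotopies of triples lift. Indeed, isotopy extension reduces us to a homotopy which fixes $N_0$ and $\widetilde H$, and fixes $f_ig$ near $\widetilde H$. Near $\widetilde H$, the section is then a family of maps $\widetilde H\to H$ parametrized by the value of $f_i$, and transversality is a condition on each member of this family separately. So the homotopy, with its frames, can be inserted in a collar of $\widetilde H$.

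The fiber over a triple is the product of the space of extensions over $N'$ and the space of extensions over $N''$. The first factor depends only on the part of $J_i$ to the left of $c$. The second depends only on the part to the right. Hence each fiber of (\ref{square}) has the form
\[
\begin{array}{ccc}
A\times B&\longrightarrow&A\times B'\\
\downarrow&&\downarrow\\
A'\times B&\longrightarrow&A'\times B'~,
\end{array}
\]
which is a pullback. This proves the claim.

Take $J'$ to be a single interval, and pass to the limit over nonempty $J''$. We obtain
\[
F^{-1}~\simeq~F^0\underset{\Tot F^{1+\bullet}}\times\Tot F^\bullet~.
\]
The shifted cosimplicial space $F^{1+\bullet}$ has an extra codegeneracy, so $F^0\to\Tot F^{1+\bullet}$ is an equivalence. Therefore $F^{-1}\simeq\Tot F^\bullet$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
A compactly supported section of $M^+$ over $N$ consists, up to contractible choice, of a compact submanifold $N_0\subset N$ of codimension zero, a local diffeomorphism $N_0\to\overline M$ preserving boundaries, and a homotopy between the two framings of $N_0$. Such a local diffeomorphism is a finite covering. Hence
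\[
\Cov^{\fr}(M,N)~\simeq~\Map^{\ast/}(N^+,M^+)~,
\]
and the map of the theorem is given by the functoriality of $\int$ on $\cM_n$.

By Proposition~\ref{source}, the functor $\int_M$ is the colimit of the functors corepresented by the $\sL\Pi M_J$. The Yoneda lemma and Propositions~\ref{free} and~\ref{target} now give equivalences
\[
\Nat\Bigl(\int_M,\int_N\Bigr)~\simeq~\lim_J\int_N\sL\Pi M_J~\simeq~\lim_J\Map^{\ast/}(N^+,M_J)~\simeq~\Map^{\ast/}(N^+,M^+)~.
\]
All of these are equivalences under $\Map^{\ast/}(N^+,M^+)$, by naturality of the map in Proposition~\ref{free}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
The framed embeddings are the components of $\Cov^{\fr}(M,N)$ on which the covering has degree one.

Suppose $M$ and $N$ are closed. Then $\widetilde M$ is a union of components of $N$. A point of $\Cov^{\fr}(M,N)$ thus determines a matrix of nonnegative degrees, indexed by $\pi_0M\times\pi_0N$, and composition multiplies these matrices. If the point is invertible, its matrix has a nonnegative integer inverse, and so is a permutation matrix. The invertible points are therefore exactly the framed diffeomorphisms.
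\end{proof}

\end{document}
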